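\documentclass[a4paper,11pt]{article}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmknots}{Theorem~\ref{thm:knots}}
\numberwithin{equation}{section}

\DeclareMathOperator{\tw}{tw}
\newcommand{\tri}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sheets}{\mathfrak S}
\newcommand{\rings}{\mathfrak R}

\title{Complexity of Dehn fillings up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact, orientable, irreducible 3--manifold bounded by an incompressible torus. Jaco, Rubinstein, Spreer and Tillmann determined the complexity of certain sequences of even Dehn fillings of $M$ up to an additive constant. We do this for all slopes outside an arbitrarily small neighbourhood of the rational longitude: the complexity differs by a bounded amount from the sum of the partial quotients of the slope. If the rational longitude is non-zero in $H_1(M;\Z)$, the same holds for all slopes. For surgeries of slope at least one in absolute value on a knot in the three-sphere, the gap between our bounds is linear in the crossing number. The proof averages a bound on rational genus over the characters of a cyclic group.
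\end{abstract}

\section{Introduction}

The \textbf{complexity} $c(N)$ of a closed 3--manifold $N$ is the least number of tetrahedra in a semi-simplicial triangulation of $N$. For irreducible manifolds it agrees, with three exceptions, with the invariant introduced by Matveev \cite{Mat}. Any triangulation gives an upper bound, but lower bounds of comparable size are hard to find.

Several families are understood up to a multiplicative constant, for instance integral surgeries on a fixed knot (Cha \cite{Cha}) and elliptic and sol manifolds (Lackenby and Purcell \cite{LP}). Jaco, Rubinstein and Tillmann \cite{JRT} obtained exact values for families of lens spaces from surfaces dual to $\Z_2$--classes. Hobkirk and Spreer \cite{Hob,HS} recently treated $L(3n,1)$ using folded surfaces dual to $\Z_3$--classes.

Now let $M$ be compact, orientable and irreducible, with boundary an incompressible torus, and let $\tri$ be a triangulation of $M$ with two boundary triangles. Jaco, Rubinstein, Spreer and Tillmann \cite[Theorem 5]{JRST} found sequences of slopes $\alpha_k$ with
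\[ 2k\;\le\; c(M(\alpha_k))\;\le\; 2k+13|\tri|+7 .\]
These slopes are special. They vanish in $H_1(M;\Z_2)$, and they lie on paths in the Farey tessellation that eventually meet a new such slope at every second step. Along other paths the $\Z_2$--norm can miss a fixed proportion of the tetrahedra.

\medskip

We remove both conditions. Frame $\partial M$ so that the rational longitude $\lambda$ has slope $0$. For $\alpha\in\Q\setminus\{0\}$, let $s(\alpha)=a_0+\dots+a_r$, where $|\alpha|=[a_0;a_1,\dots,a_r]$ is the regular continued fraction, and put
\[
\tw(\alpha)=\begin{cases}\lfloor 1/|\alpha|\rfloor&\text{if $\lambda=0$ in $H_1(M;\Z)$,}\\ 0&\text{otherwise.}\end{cases}
\]
Let $d_0$ be the number of flips from the boundary of $\tri$ to the triangulation with slopes $0,1,\infty$. The constant $\kappa(M)$ below is defined in Section~\ref{ssec:floer} from the correction terms of $M(0)$ and $M(\infty)$.

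\begin{thmmain}
Let $M$ and $\tri$ be as above. For every $\alpha\in\Q\setminus\{0\}$ such that $M(\alpha)$ is irreducible,
\[ s(\alpha)-\tw(\alpha)-7|\tri|-6\kappa(M)-9\;\le\; c(M(\alpha))\;\le\; s(\alpha)+|\tri|+d_0 .\]
\end{thmmain}

At most three fillings are reducible \cite{GL}. Hence
\begin{equation}\label{eq:goal}
c(M(\alpha))=s(\alpha)+O(1)
\end{equation}
uniformly on the complement of any neighbourhood of $\lambda$ in $\R\cup\{\infty\}$. If $\lambda$ is non-zero in $H_1(M;\Z)$, then \eqref{eq:goal} holds uniformly over all slopes.

For knots in the three-sphere the constants can be read off from a diagram.

\begin{thmknots}
Let $M$ be the exterior of a non-trivial knot of crossing number $n$ in $\mathbb S^3$, with the standard framing. For every $\alpha\in\Q\setminus\{0\}$ such that $M(\alpha)$ is irreducible,
\[ s(\alpha)-\lfloor 1/|\alpha|\rfloor-13n-3\;\le\; c(M(\alpha))\;\le\; s(\alpha)+1408(n-1).\]
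\end{thmknots}

The corresponding result \cite[Theorem 8]{JRST} treats large even integers, and its \textbf{gap}, the difference of the two bounds, is exponential in $n$. Here the gap is linear in $n$ for all $|\alpha|\ge1$. For the figure eight knot we get a gap of $12$ for all $|\alpha|>1$.

Two things are not proved. First, we expect \eqref{eq:goal} for all slopes of every $M$, but we cannot remove the term $\tw(\alpha)$. It counts twists along a null-homologous longitude, which our abelian method does not detect. In particular, we get nothing for $1/k$--surgeries on knots in $\mathbb S^3$. Second, for general $M$ we do not claim that the gap is linear in $|\tri|$, as it is for the sequences in \cite{JRST}.

\medskip

The proof has three steps. Given a one-vertex triangulation of $N$ and a character $\varphi\colon H_1(N)\to\Q/\Z$, we construct a knot dual to $\varphi$ whose rational genus is bounded by an explicit cost $U(\varphi)$. If $N=M(\alpha)$, a theorem of Ni and Wu \cite{NW} then bounds $U(\varphi)$ from below by a sum with one term for each step of the Euclidean algorithm. Finally, we average over $\varphi$. With suitable weights, each homologically non-trivial step contributes exactly $1/6$ to the lower bound, whereas the average cost of a well-chosen minimal triangulation is at most $1/6$ per tetrahedron, up to a bounded error.

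The surfaces we start from are the folded surfaces of Turaev \cite{Tur}; see also \cite{Hob}. Averaging dual surfaces was used by Swartz \cite{Swa} within a single $\Z_2$--class. The use of two definite 4--manifolds inside a blow-up follows work of Ozsv\'ath and Szab\'o \cite{OS} and Greene \cite{Gre} on alternating links. Our treatment of edges of degree three, by layered solid tori and edge flips, is modelled on \cite{JRT,JRT2}.

\section{Background}

We refer to \cite{JR,JRT} for triangulations. A \textbf{wedge} is an edge of a tetrahedron before identifications, so the degree of an edge is its number of wedges. Graphs have nodes and arcs. Homology has integer coefficients unless stated otherwise.

\subsection{Slopes and the Farey tessellation}\label{ssec:slopes}

The \textbf{rational longitude} $\lambda$ is the primitive class in $H_1(\partial M)$, unique up to sign, that has finite order in $H_1(M)$. Complete it to a basis $(\mu,\lambda)$, and give $p\mu+q\lambda$ the slope $p/q$.

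\begin{lemma}\label{lem:upper}
For every $\alpha\in\Q\setminus\{0\}$ we have $c(M(\alpha))\le s(\alpha)+|\tri|+d_0$.
\end{lemma}

\begin{proof}
We use the construction in \cite[Section 3.2]{JRST}. Layering a tetrahedron moves the boundary to an adjacent Farey triangle, and folding the boundary fills along the new vertex of an adjacent triangle. A triangle from which $\alpha$ can be filled lies at distance $s(\alpha)-2$ from $(0,1,\infty)$ if $0<\alpha\ne1$, at distance $1$ if $\alpha=1$, and at distance $s(\alpha)-1$ if $\alpha<0$.
\end{proof}

For lower bounds we may change the sign of $\mu$, so let $\alpha=p\mu+q\lambda$ with $p,q\ge1$, and write $s=s(\alpha)$. Start with $(u_1,v_1)=(\mu,\lambda)$. Given $(u_i,v_i)$, write $\alpha=p_iu_i+q_iv_i$ and set
\[
(u_{i+1},v_{i+1},\gamma_i)=\begin{cases}(u_i+v_i,\;v_i,\;v_i)&\text{if }p_i<q_i,\\ (u_i,\;u_i+v_i,\;u_i)&\text{if }p_i\ge q_i.\end{cases}
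\]
This is the subtractive Euclidean algorithm, and it ends with $v_{s+1}=\alpha$. We call $\gamma_1,\dots,\gamma_s$ the \textbf{pivots} of $\alpha$.

\begin{lemma}\label{lem:pivots}
There is a surjection from $H_1(M(\alpha))$ to a finite cyclic group under which $\gamma_i$ has non-zero image for exactly $s(\alpha)-\tw(\alpha)$ indices $i$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $\lambda$ in $H_1(M)$. The image of $H_1(\partial M)$ in $H_1(M(\alpha))$ is $\Z^2/\langle\alpha,m\lambda\rangle$. Intersection with $\alpha$ identifies it with $\Z_{mp}$ and sends $\gamma_i$ to $\pm\min(p_i,q_i)$. This minimum lies between $1$ and $p$, and equals $p$ for exactly $\lfloor q/p\rfloor$ indices. Embed $\Z_{mp}$ in the divisible group $\Q/\Z$, extend to $H_1(M(\alpha))$, and take the image.
\end{proof}

\subsection{Correction terms}\label{ssec:floer}

A \textbf{rational Seifert surface of degree} $m\ge1$ for a knot $K$ is a connected, oriented, properly embedded surface in the exterior of $K$ whose boundary consists of coherently oriented parallel curves, crossing a meridian $m$ times in total. We write $d(Y,\mathfrak t)$ for the Heegaard Floer correction terms of a rational homology sphere.

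\begin{theorem}[Ni--Wu {\cite[Theorem 1.1]{NW}}]\label{thm:NW}
If a knot $K$ in a rational homology sphere $Y$ has a rational Seifert surface $\Sigma$ of degree $m$, then for every spin$^c$ structure $\mathfrak t$,
\[ d(Y,\mathfrak t\pm\mathrm{PD}[K])-d(Y,\mathfrak t)\le 1-\chi(\Sigma)/m .\]
\end{theorem}

Behrens and Golla \cite{BG} extend $d$ to an invariant $\underline d(Y,\mathfrak t)$ of any closed oriented 3--manifold with a torsion spin$^c$ structure. It is additive under connected sums. Put $\delta(Y,\mathfrak t)=\underline d(Y,\mathfrak t)+b_1(Y)/2$.

\begin{theorem}[Behrens--Golla {\cite[Theorem 1.1]{BG}}]\label{thm:BG}
Let $X$ be a smooth, compact, connected, negative semidefinite 4--manifold with boundary components $Y_j$. If a spin$^c$ structure $\mathfrak s$ on $X$ is torsion on $\partial X$, then
\[ c_1(\mathfrak s)^2+b_2^-(X)\le4\sum\nolimits_j\delta(Y_j,\mathfrak s|_{Y_j}).\]
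\end{theorem}

The cited statement is for connected boundary; the general case follows by drilling out arcs. Let $\delta(Y)$ be the maximum of $\delta(\pm Y,\mathfrak t)$ over both orientations and the finitely many torsion spin$^c$ structures. Taking $X=Y\times[0,1]$ shows that $\delta(Y)\ge0$. We define
\[ \kappa(M)=\delta(M(\mu))+\delta(M(\lambda)).\]

\subsection{Minimal triangulations}\label{ssec:minimal}

The one-tetrahedron solid torus $\mathcal S_1$ has edges $e_1,e_2,e_3$ with three, two and one wedges. Its dual loop is homotopic to the core. Layering on $e_2$ gives the solid torus $\mathcal S_2$. There $e_2$ is interior, $e_1$ has five wedges, and the new edge $e_4$ has one. Each $e_j$ is homotopic to $j$ times the core.

Let $N$ be closed, orientable and irreducible with $c(N)\ge3$. Then every minimal triangulation of $N$ has one vertex and no edge of degree one or two, and each edge of degree three is the edge $e_2$ of a copy of $\mathcal S_2$; see \cite{JR} and \cite[Sections 2.2 and 3.1]{JRT}. A tetrahedron with two faces glued together is a copy of $\mathcal S_1$, as the other orientable gluing creates an edge of degree one. If $c(N)\le2$, some minimal triangulation still has one vertex: for the exceptions $\mathbb S^3$, $\R P^3$ and $L(3,1)$ in \cite{JR}, take a minimal layered triangulation.

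\subsection{Averaging over characters}

For $x\in\R/\Z$ let $\{x\}\in[0,1)$ be its representative, let $\|x\|$ be its distance from $0$, and put $\beta(x)=\{x\}(1-\{x\})$. Then
\begin{equation}\label{eq:beta}
\|x\|=2\beta(x)-\tfrac12\beta(2x),\qquad
\min(\|x\|,\|y\|)=\beta(x)+\beta(y)-\tfrac12\beta(x+y)-\tfrac12\beta(x-y).
\end{equation}

Let $G$ be a finite cyclic group, and let $\iota$ be its element of order two, if there is one. Choose a random character $\varphi\colon G\to\Q/\Z$ as follows. Independently for each prime $\ell$ dividing $|G|$, make $\varphi$ injective on the $\ell$--primary part of $G$ with probability $\ell/(\ell+1)$. Choose uniformly among the injective, respectively non-injective, possibilities. Call $\varphi$ \textbf{odd} if $\varphi(\iota)=1/2$. For a function $X$ of $\varphi$ we write
\[ \av X=6\,\mathbb E[X].\]

\begin{lemma}\label{lem:average}
Let $g,g'\in G$ be non-zero.
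\begin{enumerate}
\item[(a)] $\av{\beta(\varphi(g))}=1$.
\item[(b)] $\av{\|\varphi(g)\|}$ equals $2$ if $g=\iota$, and $3/2$ otherwise.
\item[(c)] If $\iota$ exists and $g,g'\ne\iota$, then $\av{1_{\varphi\ \mathrm{odd}}\cdot\min(\|\varphi(g)\|,\|\varphi(g')\|)}\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y$ of $\ell$--power order, $\psi(y)=\mathbb E[e^{2\pi i\varphi(y)}]$ is $1$ if $y=0$, is $-1/(\ell^2-1)$ if $y$ has order $\ell$, and is $0$ otherwise. The Fourier series $6\beta(x)=1-6\pi^{-2}\sum_{k\ge1}k^{-2}\cos2\pi kx$ gives
\[ \av{\beta(\varphi(g))}=1-\prod_\ell\Big((1-\ell^{-2})\sum_{j\ge0}\ell^{-2j}\psi(\ell^jg_\ell)\Big),\]
where $g_\ell$ is the $\ell$--primary part of $g$. The factor at $\ell$ is $1$ if $g_\ell=0$, and $0$ otherwise. This proves (a), and (b) follows from \eqref{eq:beta}.

Now condition on $\varphi$ being odd, which has probability $2/3$. The only change is that $\psi(\iota)=-1$. So the value in (a) becomes $1+2\cdot4^{-a}$ if $g$ has order $2^a$, and remains $1$ for all other $g\neq 0$. If neither of $g\pm g'$ is $\iota$, then \eqref{eq:beta} bounds the conditional value of $\av{\min}$ below by $2-9/8$. Otherwise the minimum equals $\frac12\|\varphi(2g)\|$, and \eqref{eq:beta} gives at least $3/4$. This proves (c).
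\end{proof}

\section{A lower bound for the cost of a character}

Let $\tri$ be a one-vertex triangulation of a closed oriented 3--manifold $N$, with dual graph $\Gamma$, and let $\varphi\colon H_1(N)\to\Q/\Z$ be a character. For an edge $e$, a face $f$ and a tetrahedron $\Delta$ put
\[ w_e=\|\varphi(e)\|,\qquad \sigma_f=\frac12\sum_{e\subset f}w_e,\qquad \sigma_\Delta=\max_{f\subset\Delta}\sigma_f,\qquad F_\Delta=\frac12\sum_{e\subset\Delta}w_e-\sigma_\Delta ,\]
where the sums have three and six terms. Note that $\sigma_f\le1/2$. Let $\Gamma_t\subset\Gamma$ consist of the nodes and arcs with $\sigma>t$, and let $k(t)$ be its number of components. The \textbf{cost} of $\varphi$ is
\begin{equation}\label{eq:cost}
U=W-\sum_ew_e,\qquad\text{where}\qquad W=\sum_\Delta F_\Delta+2\int_0^{1/2}k(t)\,dt .
\end{equation}

\subsection{Knots from characters}

\begin{proposition}\label{prop:knot}
If $\varphi\ne0$, there is a knot $K\subset N$ with a rational Seifert surface $\Sigma$, of some degree $m$, such that $1-\chi(\Sigma)/m\le U(\varphi)$. Moreover, the character $\varphi'\colon\gamma\mapsto(\gamma\cdot\Sigma)/m$ agrees with $\varphi$ on the torsion subgroup of $H_1(N)$.
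\end{proposition}

\begin{proof}
\emph{A surface bounded by a link.} Let $m$ be the order of $\varphi$. Lift $\varphi$ to a 1--cochain $\omega$ with $|\omega(e)|=w_e$, and mark $mw_e$ points on each edge $e$, cooriented by the sign of $\omega$. Call a face \textbf{singular} if $\omega$ sums to $\pm1$ around it. Such a face has $\sigma_f=1/2$, and we join its $m$ marked points to its centre. In any other face, one side has weight $\sigma_f$, which is the sum of the other two weights. We join the points on each of the other two sides to this long side by parallel arcs.

A tetrahedron $\Delta$ has zero, two or four singular faces.
\begin{itemize}
\item If there are none, then $\omega(ij)=x_j-x_i$ for real numbers $x_0\le x_1\le x_2\le x_3$ with successive gaps $a,b,c$. The arcs bound $m(a+c)$ normal triangles and $mb$ quadrilaterals, and $F_\Delta=(a+c)/2+b$.
\item If there are two, the same description holds, except that $\omega(03)=x_3-x_0-1\le0$ on their common edge $03$. Join the centres of the singular faces by an arc around this edge. Truncate the same $m(a+b+c)$ discs along this arc, and span $mw_{03}$ new discs between the arc and the edge. Again $F_\Delta=(a+c)/2+b$.
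\item If there are four, then two opposite edges have weight $0$ and the others have weight $1/2$. Take $m/2$ parallel quadrilaterals, pinched along two arcs that cut off opposite corners. Here $F_\Delta=1/2$.
\end{itemize}
The arcs between centres form a link $L$, along which $m$ coherently oriented sheets meet. We obtain an oriented surface $\Sigma$ in the exterior of $L$ that is dual to $m\varphi$ modulo $m$. Each marked point contributes $1$ to $\chi(\Sigma)$, and each disc with $j$ sides in faces contributes $1-j/2$. So $-\chi(\Sigma)/m=\sum F_\Delta-\sum w_e$.

\emph{Two moves.} We now modify $(L,\Sigma)$ inside balls and keep track of $P=|L|-\chi(\Sigma)/m$, where $|L|$ is the number of components. First, for each edge with $w_e>0$, puncture the $mw_e$ sheets crossing $e$. Add to $L$ a small circle around $e$, on which these sheets now end, and span it by $m-mw_e$ oppositely oriented discs. This raises $P$ by $2w_e$.

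Second, suppose that $mw$ parallel arcs, in consecutive sheets, join two different components of $L$. Band these components together along the arcs. The $mw$ sheets are cut along the arcs, and the other $m-mw$ sheets at each end are joined by bands. This changes $P$ by $-1+(1-2w)=-2w$.

\emph{Connecting the link.} Form a weighted graph $\mathcal B$. Its nodes are the original components of $L$, of weight $1/2$, and the new circles, of weight $w_e$. It has an arc of weight $w$ for each of the above families of $mw$ parallel arcs in a face. Add arcs of weight zero between the circles, running past the vertex of $\tri$ in the complement of $\Sigma$, to make $\mathcal B$ connected. After small displacements all the corresponding bands are disjoint. Perform the second move along a spanning tree of maximal weight. The result is a knot $K$.

By the greedy algorithm, the total weight of the nodes minus that of the tree is $\int_0^{1/2}k_{\mathcal B}(t)\,dt$. Here $k_{\mathcal B}(t)$ counts the components of the subgraph $\mathcal B_t$ of nodes and arcs of weight more than $t$. Hence
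\[ 1-\chi(\Sigma)/m=\sum F_\Delta-\sum w_e+2\int_0^{1/2}k_{\mathcal B}(t)\,dt .\]
The nodes of $\mathcal B_t$ that meet a given tetrahedron are connected in $\mathcal B_t$. Indeed, in the first case above each edge leads to $03$ by passing from short to long sides. In the second case each edge leads to the arc of $L$. In the third, the two arcs are joined through an edge of weight $1/2$. Every node of $\mathcal B_t$ meets a tetrahedron of $\Gamma_t$, and every face of $\Gamma_t$ meets a node of $\mathcal B_t$. So $k_{\mathcal B}(t)\le k(t)$, and $1-\chi(\Sigma)/m\le U$.

By the first move, every component $\Sigma_j$ of $\Sigma$ has boundary. It is therefore a rational Seifert surface of some degree $m_j$, where $\sum m_j=m$. Keep a component that minimises $-\chi(\Sigma_j)/m_j$. The class dual to $\Sigma_j/m_j-\Sigma/m$ vanishes on the meridian of $K$. It thus lies in $H^1(N;\Q)$ and vanishes on torsion.
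\end{proof}

\subsection{The cost in a Dehn filling}

\begin{proposition}\label{prop:lower}
For every one-vertex triangulation of $N=M(\alpha)$ and every character $\varphi$,
\[ U(\varphi)\ge\sum_{i=1}^{s}\beta(\varphi(\gamma_i))-\kappa(M).\]
\end{proposition}

\begin{proof}
We may assume $\varphi\ne0$. Take $K$, $\Sigma$ and $\varphi'$ from Proposition~\ref{prop:knot}. The image of $H_1(\partial M)$ in $H_1(N)$ is finite, so $\varphi'=\varphi$ there.

Let $D_\mu,D_\lambda$ be the coordinate discs in the unit ball $B\subset\C^2$. Identify $\partial M\times[0,1]$ with the exterior of the Hopf link $\partial D_\mu\cup\partial D_\lambda$, so that $\mu$ and $\lambda$ are the positive meridians of the two discs. The manifold $X_0=(M\times[0,1])\cup B$, oriented by $B$, has boundary $M(\mu)\sqcup M(\lambda)$. By Mayer--Vietoris, $H_2(X_0;\Q)$ is carried by $M(\lambda)$, so the intersection form vanishes. In particular $w_2$ vanishes on $H_2(X_0)$, and so $X_0$ has a spin$^c$ structure with torsion Chern class.

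For $i=1,\dots,s$, blow up the point $D_{u_i}\cap D_{v_i}$. The exceptional curve has meridian $u_i+v_i$, and we call it $D_{u_i+v_i}$. Proper transforms keep their names. The result is $X=X_0\#s\overline{\C P}{}^2$. The class $E_i$ of the $i$-th summand has intersection $1$ with $D_{u_i}$ and $D_{v_i}$, intersection $-1$ with $D_{u_i+v_i}$, and intersection $0$ with the other curves.

The curves form a chain from $D_\mu$ to $D_\lambda$, invariant under the torus action on the blown-up ball. An invariant solid torus with core in $D_\alpha$ completes $M\times\{1/2\}$ to a copy of $N$. This splits $X$ into two pieces $X_\mu\supset M(\mu)$ and $X_\lambda\supset M(\lambda)$. Both are negative semidefinite, and $b_2^-(X_\mu)+b_2^-(X_\lambda)=s$ by additivity of the signature.

The curves contained in $X_\mu$ are the $D_u$ with $u\in\{u_1,\dots,u_s\}$. Their complement in $X_\mu$ deformation retracts to $N$, so it carries the flat line bundle with holonomy $e^{2\pi i\varphi'}$. Change the connection near each $D_u$ so as to cancel the holonomy of its meridian, with curvature $\{\varphi(u)\}$ times a Thom form. The bundle then extends over $X_\mu$, and its Chern class $\xi$ is rationally dual to $\sum_u\{\varphi(u)\}D_u$, after conjugating the bundle if necessary. This rational class extends by zero to $X$. It vanishes on $\partial X$, because the core $\partial D_\mu$ has finite order in $H_1(M(\mu))$. Its value on $E_i$ is
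\[ t_i=\begin{cases}\{\varphi(u_i)\}-\{\varphi(u_i+v_i)\}&\text{if }p_i<q_i,\\ \{\varphi(u_i)\}&\text{if }p_i\ge q_i.\end{cases}\]
Thus $|t_i|<1$ and $t_i\equiv\pm\varphi(\gamma_i)$ modulo $1$.

Choose a spin$^c$ structure $\mathfrak s$ on $X$ that is torsion on $X_0$, with $c_1(\mathfrak s)(E_i)=\pm1$ of sign opposite to $t_i$. Both $c_1(\mathfrak s)$ and $\xi$ vanish rationally on $N$ and $\partial X$. Hence
\begin{equation}\label{eq:square}
c_1(\mathfrak s|_{X_\mu}+\xi)^2+c_1(\mathfrak s|_{X_\lambda})^2+s=\sum_i\big(1-(1-2|t_i|)^2\big)=4\sum_i\beta(\varphi(\gamma_i)).
\end{equation}
The surface $\Sigma$ defines a section of the flat bundle on $N$ that vanishes transversely along $K$, so $\xi|_N=\pm\mathrm{PD}[K]$.

Suppose that $b_1(N)=0$, and orient $N$ as part of $\partial X_\mu$. Applying Theorem~\ref{thm:BG} to both pieces, and then Theorem~\ref{thm:NW}, gives
\[ \sum_i\beta(\varphi(\gamma_i))\le\kappa(M)+d(N,\mathfrak s+\xi)-d(N,\mathfrak s)\le\kappa(M)+U(\varphi).\]

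If $b_1(N)>0$, choose a link that represents a basis of $H_1(N;\Q)$ and misses $K\cup\Sigma$. This is possible because $\Sigma$ is connected and non-separating, and a multiple of any class can be corrected by meridians to have intersection zero with $\Sigma$. Integral surgery on this link gives a rational homology sphere containing $K$ and $\Sigma$. Attach the trace of the surgery to $X_\mu$, and its mirror image to $X_\lambda$. Since $N$ includes into either piece by an isomorphism on $H_1(\,\cdot\,;\Q)$, this does not change their rational second homology or intersection forms. Extend $\mathfrak s$ in the same way over both copies of the trace. Extend $\xi$ by the flat bundle, using that $\varphi'$ vanishes on the link. Then \eqref{eq:square} still holds, and the previous argument applies.
\end{proof}

\section{An upper bound for the average cost}

Let $N$ be closed, orientable and irreducible, and fix a surjection from $H_1(N)$ to a non-trivial finite cyclic group $G$. Choose an embedding $\zeta\colon G\to\C^*$ and put
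\[ h=\dim H^1(N;\C_\zeta)=\dim H_2(N;\C_\zeta).\]
The image in $G$ of an oriented edge is its \textbf{label}. A \textbf{zero edge} has label $0$.

\begin{theorem}\label{thm:average}
Some one-vertex triangulation of $N$ satisfies $\av U\le c(N)+7h+16$. If $c(N)\ge3$, then $16$ can be replaced by $4$.
\end{theorem}

We first treat complexes without zero edges, and then reduce the general case to this one.

\subsection{Complexes without zero edges}

On a single tetrahedron we can write $\varphi(ij)=x_j-x_i$ with $x_i\in\R/\Z$. For an edge $e$ of the tetrahedron, let $\sigma(e)$ be the larger value of $\sigma_f$ on the two faces containing $e$.

\begin{lemma}\label{lem:tet}
The value $\sigma_\Delta$ is attained by at least two faces, and $F_\Delta\le1/2$. Let $e=01$ and $e'=23$, let $\sum'$ run over the other four edges, and put $H=\frac12\sum' w_{ij}-\min(\sigma(e),\sigma(e'))$. Then
\[ 2H=\sum\nolimits'\beta(x_i-x_j)-\beta(x_0-x_1)-\beta(x_2-x_3)-\beta(x_0+x_1-x_2-x_3).\]
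\end{lemma}

\begin{proof}
Up to rotation and order, the four points are $0$, $a$, $a+b$, $a+b+c$ with $a,b,c\ge0$ and $a+b,\,b+c\le1/2$. The faces have values $a+b$, $b+c$, and twice $\min(a+b+c,1/2)$. Also $F_\Delta=(a+2b+c)/2$. Pair the first point with the second, third or fourth. Then $H$ equals $b$, $0$ or $\min(a,c)$, respectively. On the right-hand side, all arguments can be taken in $[0,1]$, where $\beta(x)=x-x^2$. The quadratic terms cancel, and the linear terms give twice the same three values.
\end{proof}

Suppose the labels of the tetrahedron are $g_j-g_i$, for distinct $g_0,\dots,g_3\in G$. Call the pair $(e,e')$ \textbf{balanced} if $g_0+g_1=g_2+g_3$. By Lemma~\ref{lem:average}(a),
\begin{equation}\label{eq:H}
\av H=1\ \text{ if $(e,e')$ is balanced},\qquad \av H=\tfrac12\ \text{ otherwise}.
\end{equation}
Two edges labelled $\iota$ must be opposite, and they never form a balanced pair.

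The definition \eqref{eq:cost} makes sense for any complex obtained by pairing all faces of finitely many oriented tetrahedra by orientation-reversing maps, equipped with a $G$--valued cocycle. Its vertex links may be arbitrary closed surfaces.

\begin{proposition}\label{prop:nonzero}
If such a complex is connected, has $n$ tetrahedra and $E$ edges, and has no zero edge, then
\[ \av U\le n+\tfrac92-\tfrac32(E-n).\]
\end{proposition}

\begin{proof}
Let $E_\iota$ be the number of edges labelled $\iota$. By Lemma~\ref{lem:average}(b), we must show
\begin{equation}\label{eq:W}
\av W\le\tfrac52n+\tfrac92+\tfrac12E_\iota .
\end{equation}

We first note that no graph $\Gamma_t$ has a bridge. Let $\sigma_f>t$. If $f$ has a side $e$ with $w_e>t$, the dual cycle around $e$ lies in $\Gamma_t$. Its coefficient at $f$ is non-zero, since a face containing $e$ with both orientations has a zero side. If there is no such side, then $f$ is singular for any lift $\omega$, and the coboundary of $\omega$ is a dual cycle in $\Gamma_t$ through $f$.

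We prove \eqref{eq:W} by induction in a slightly larger class. We allow any connected 4--valent graph whose nodes are tetrahedra with non-zero labels, whose arcs pair faces with the same function $\varphi\mapsto\sigma_f$, and for which no $\Gamma_t$ has a bridge. A face has $\av{\sigma_f}=5/2$ if it has a side labelled $\iota$, and $9/4$ otherwise. So the wedges labelled $\iota$ still form closed trails, and $E_\iota$ denotes their number.

\paragraph{Two arcs separate the graph.} As there are no bridges, the two arcs have the same function $\sigma_f$. Cut them and join the two loose ends on each side. This gives two smaller graphs in our class. If $\sigma_f>t$, then a cycle in $\Gamma_t$ passes through both arcs. Hence $k(t)=k'(t)+k''(t)-1_{\sigma_f>t}$, and $W=W'+W''-2\sigma_f$. Either $\av{2\sigma_f}=9/2$ and $E_\iota=E'_\iota+E''_\iota$, or $\av{2\sigma_f}=5$ and $E_\iota=E'_\iota+E''_\iota-1$. In both cases \eqref{eq:W} follows by induction.

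\paragraph{One node.} Let $e,e'$ be the edges common to the two pairs of matched faces. Then $\sigma(e)+\sigma(e')$ is half the sum of the six weights, so
\[ W=F_\Delta+2\sigma_\Delta=H+w_e+w_{e'}+\tfrac12\sum\nolimits'w_{ij}.\]
By \eqref{eq:H}, $\av W\le7$ if no label is $\iota$, and $\av W\le15/2$ otherwise.

\paragraph{The remaining case.} Now $n\ge2$, and the graph has no loop and no cut node. So it has an $st$--numbering \cite{LEC}: an order of the nodes in which all but the first have an earlier neighbour, and all but the last have a later one. Let $\sigma^-_\Delta$ and $\sigma^+_\Delta$ be the maxima of $\sigma_f$ over the faces leading to earlier and later nodes, with an empty maximum equal to zero. Call $\Delta$ a \textbf{source} at level $t$ if $\sigma_\Delta^-\le t<\sigma_\Delta$, and define a \textbf{sink} using $\sigma^+_\Delta$. Each component of $\Gamma_t$ contains a source and a sink. Bound one copy of $k(t)$ by the number of sources, and the other by the number of sinks. This gives
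\[ W\le\sum_\Delta C_\Delta,\qquad C_\Delta=\frac12\sum_{e\subset\Delta}w_e-\min(\sigma^-_\Delta,\sigma^+_\Delta).\]
There are three kinds of node.
\begin{itemize}
\item For the first and last node, $\av{C_\Delta}$ is $9/2$, plus $1/4$ for each wedge labelled $\iota$.
\item Suppose there is exactly one earlier face, or exactly one later face. By Lemma~\ref{lem:tet}, $C_\Delta$ is half the weight of the three edges not in that face. So $\av{C_\Delta}\le5/2$.
\item Otherwise let $e$ be common to the two later faces and $e'$ to the two earlier ones. Then $C_\Delta=H+\frac12(w_e+w_{e'})$. So $\av{C_\Delta}\le5/2$, unless $(e,e')$ is balanced and one of the two edges is labelled $\iota$. In that case $\av{C_\Delta}=5/2+1/4$, and we call $\Delta$ an \textbf{upper} or \textbf{lower exception} according as this edge is $e$ or $e'$.
\end{itemize}

Most exceptions are paid for by overcounting. In an upper exception, the earlier faces have labels $u$, $\iota-u$, $\iota-2u$ up to sign, where $2u\notin\{0,\iota\}$. For odd $\varphi$, this node is a source on an interval of levels of length $\frac12\|\varphi(2u)\|$ ending at $1/2$. Moreover, each $\iota$--trail then lies in a single component of every $\Gamma_t$ with $t<1/2$.

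Choose a leader on each trail that contains an upper exception. The leader is the first node of the order if the trail contains it, and otherwise one of the upper exceptions. In the former case it is a source at all levels when $\varphi$ is odd. An exception lies on only one trail. So, for odd $\varphi$, an upper exception that is not a leader need not be counted at the levels where its leader is also a source. By Lemma~\ref{lem:average}(c), this lowers our bound on $\av W$ by at least $1/4$ for each such exception.

The exceptions that are leaders, together with the $\iota$--wedges of the first node, number at most $E_\iota+1$. The same argument applies to sinks and lower exceptions. Hence
\[ \av W\le\tfrac52(n-2)+9+2\cdot\tfrac14(E_\iota+1),\]
which is \eqref{eq:W}.
\end{proof}

\subsection{Zero edges of low degree}

Assume $c(N)\ge3$. The zero edges of a tetrahedron partition its four vertices. We say that it has type $A$, $B$, $Q$, $T$ or $Z$ if the partition is
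\[1+1+1+1,\qquad 2+1+1,\qquad 2+2,\qquad 3+1\qquad\text{or}\qquad 4,\]
respectively. Write $n_A,\dots,n_Z$ for the numbers of tetrahedra of each type, and $E_0$ for the number of zero edges. A face is \textbf{regular}, \textbf{thin} or \textbf{null} if it has zero, one or three zero sides.

Among the minimal triangulations of $N$, fix one that minimises $(E_0,n_Q)$ lexicographically. Then
\begin{equation}\label{eq:flip}
\text{no zero edge of degree four lies in four distinct tetrahedra, one of which has type $Q$.}
\end{equation}
Indeed, the vertices around such an edge have labels $u,u,x,y$ relative to it, with $u\neq0$. If $x\ne u$ or $y\ne u$, a 4--4 move lowers $E_0$. Otherwise a 4--4 move preserves $E_0$ and replaces four tetrahedra of type $Q$ by four of type $T$.

We need a supply of twisted chains. Glue some tetrahedra along some of their face pairings, and suppose that all the remaining faces are thin. Passing from face to face across the non-zero edges of the resulting boundary divides these faces into cyclic sequences, called \textbf{rings}. A ring is an annulus whose two sides consist of zero edges and vertices. So it lifts to the $G$--cover of $N$. The lift of a ring $o$ defines a chain $z_o\in C_2(N;\C_\zeta)$ whose boundary is supported on the zero sides of its faces.

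\begin{lemma}\label{lem:degree}
$4E_0\le n_B+2n_Q+3n_T+6n_Z+2(h+1)$.
\end{lemma}

\begin{proof}
We must show that $\sum(\deg e-4)\ge-2(h+1)$, summed over the zero edges.

A \textbf{tower} is a maximal sequence of distinct tetrahedra of type $Q$ in which the first is a copy of $\mathcal S_1$ and consecutive ones share two faces. The core of this $\mathcal S_1$ has label $\iota$. If a tower is the whole triangulation, there are at most two edges of degree three, and we are done. Otherwise distinct towers have no tetrahedron in common. Each has two exit faces, and their zero sides are the same edge, its \textbf{exit edge}.

\paragraph{Claim 1:} At most $2(h+1)$ towers share their exit edge with another tower.

\medskip
Let $z_j$ be the sum of the ring chains of the $j$-th tower. It involves both exit faces, and $\partial z_j$ is a multiple of the exit edge. Suppose $\sum a_jz_j=\partial\xi$. The dual loop of $\mathcal S_1$ has holonomy $-1$, so $\xi$ vanishes on every tower. Each face not interior to a tower gives a relation between two coefficients, each being some $a_j$ or a coefficient of $\xi$ outside the towers. Either coefficient determines the other. As $\Gamma$ is connected, the solutions $(a_j)$ form a space of dimension at most one. So the vectors $(a_j)$ giving cycles form a space of dimension at most $h+1$. Hence the number of towers exceeds the number of exit edges by at most $h+1$, which proves the claim.

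\paragraph{Claim 2:} If a tower starts with $\mathcal S_2$ and does not share its exit edge $e$, then $\deg e\ge5$.

\medskip
The number of wedges of $e$ inside the tower is odd. It is one for $\mathcal S_2$, and each further tetrahedron either adds two, or closes up the old exit edge and creates a new one with one wedge. There are at least two wedges outside, since a single one would lie in a tetrahedron of type $Q$ extending the tower.

So if $\deg e\le4$, there is one wedge inside, and two or three outside. By minimality and \eqref{eq:flip}, two outside wedges lie in the same tetrahedron $\Delta$. Suppose these are the first and the last. Then $\Delta$ is glued to both exit faces, so by maximality it has type $T$. Both wedges then lie in its only null face. This face would be glued to itself or to two different faces, which is impossible.

Hence there are three outside wedges, and exactly two consecutive ones lie in $\Delta$. Then $\Delta$ is a copy of $\mathcal S_1$ with a thin face and two zero wedges, so it has type $Q$. Its two neighbours are distinct. So it is itself a tower with exit edge $e$, a contradiction. This proves the claim.

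\medskip
Each zero edge of degree three lies in a copy of $\mathcal S_2$ whose core has label $\iota$ or $0$. In the first case the copy starts a tower; assign it to the exit edge, unless that edge is shared. In the second case assign it to its edge $e_1$, which is a zero edge. Copies of the second kind have no tetrahedron in common, as otherwise they would fill $N$ and $G$ would be trivial. Suppose an edge receives $r$ copies of the second kind and $\epsilon\in\{0,1\}$ of the first, with $r+\epsilon\ge1$. Its degree is at least $4+r+\epsilon$: this is Claim 2 if $r=0$, and otherwise the degree is at least $5r+\epsilon$. By Claim 1, at most $2(h+1)$ edges of degree three are left unassigned.
\end{proof}

\subsection{The general case}

Glue the tetrahedra of types $A$ and $B$ along their regular faces only, and call the components \textbf{blocks}. Let $\rings$ be the set of rings of all blocks. In a block $C$, flatten each tetrahedron of type $B$ by collapsing its zero edge, as in the crushing procedure of \cite{JR}. Let $n_C$, $E_C$ and $V_C$ be the numbers of tetrahedra, edges and vertices of the flattened block. Let $U_C$ be its cost, and put $\chi_C=E_C-n_C$. Its edges correspond to the rings of $C$, together with the edges of $C$ that lie in no thin face.

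If $n_C>0$, then Proposition~\ref{prop:nonzero} applies. Also $\chi_C$ is half the total Euler characteristic of the vertex links, so $\chi_C\le V_C$. If $n_C=0$, the block is a cycle of tetrahedra of type $B$. It flattens to a triangle $f$ modulo a rotation, and we set $U_C=2\sigma_f-\sum_ew_e$. Then either $\chi_C=V_C=3$ and $U_C=0$, or $\chi_C=V_C=1$, the label has order three, and $\av{U_C}=3$.

Call $C$ \textbf{exact} if the labels form a coboundary on the flattened block. Equivalently, every loop in its dual graph has label zero. An exact block has $V_C\ge3$. A vertex of a flattened block is \textbf{free} if it meets no edge labelled $\iota$. Put $\epsilon_C=1/2$ if $C$ is exact, $V_C=4$ and no vertex is free, and put $\epsilon_C=0$ otherwise. In all cases,
\begin{equation}\label{eq:block}
\av{U_C}\le n_C+\tfrac92-\tfrac32\chi_C-\epsilon_C .
\end{equation}
Only the case $\epsilon_C=1/2$ is new. There the labels are the coboundary of a function with values $0,\iota,u,u+\iota$. All faces have the same function $\sigma_f$, so $k(t)\le1$ and $\av W=\frac52n_C+5$. As $E_\iota\ge2$, this gives \eqref{eq:block}. Note also that an exact block with $V_C=3$ has a free vertex.

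Next we build a closed surface. Take the normal quadrilateral or triangle that meets the non-zero edges in each tetrahedron of type $Q$ or $T$. For each ring in $\rings$ take a polygon with one side for each of its faces. Glue these discs along the thin faces. We call the components \textbf{sheets}, and denote the set of sheets by $\sheets$. The vertices of the sheets are the non-zero edges that lie in a thin face. Those on one sheet $S$ have the same label up to sign, and hence a common weight $w_S$. A ring $o$ on $S$ has this label and the weight $w_o=w_S$.

Let $\mathcal G$ be the graph whose nodes are the blocks and sheets, and whose arcs are the rings. Let $y$ be its number of components. Let $\mathcal G_\iota$ consist of all nodes and the rings labelled $\iota$. Extend a maximal forest of $\mathcal G_\iota$ to a maximal forest $\mathcal F$ of $\mathcal G$. Let $r$ be the number of rings outside $\mathcal F$ that are not labelled $\iota$.

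\begin{lemma}\label{lem:assemble}
$\displaystyle\av U\le c(N)-\tfrac12(n_B+n_T)-r+4y+h-1+\sum_C\big(\tfrac12(V_C+1)-\epsilon_C\big)$.
\end{lemma}

\begin{proof}
For types $Q$, $T$ and $Z$ we have $F_\Delta=w_S$, $w_S/2$ and $0$. For type $B$, each of the two thin faces contributes half the weight of its ring to $F_\Delta$. Suppose a sheet $S$ has $E_S$ vertices, $q_S$ quadrilaterals, $t_S$ triangles, and $r_S$ ring polygons with $k_S$ sides in total. Then
\begin{equation}\label{eq:sheet}
\chi(S)=E_S-q_S-\tfrac12t_S-\tfrac12k_S+r_S .
\end{equation}
So $\sum F_\Delta-\sum w_e$ equals the sum of the same expressions for the flattened blocks, plus $\sum_S(2r_S-\chi(S))w_S$. The second copy of $r_S$ appears because each ring is an edge of a flattened block.

For type $B$, $\sigma_\Delta$ is the common value of the two regular faces. So flattening does not change the function $k_C(t)$ of a block. If $w_S>t$, then all tetrahedra around the edges on $S$ lie in one component of $\Gamma_t$. Therefore
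\[ k(t)\le\sum_Ck_C(t)+\#\{S:w_S>t\}-\#\{o\in\mathcal F:w_o>t\}.\]
Together these give
\[ U\le\sum_CU_C+\sum_S(2-\chi(S))w_S+2\sum_{o\notin\mathcal F}w_o .\]
All coefficients of weights here are non-negative. Let $\eta=\sum_S(2-\chi(S))+2b_1(\mathcal G)$ be their sum. By Lemma~\ref{lem:average}(b),
\[\av U\le\sum_C\av{U_C}+2\eta-r.\]

The triangulation has $c(N)+1=E_0+\sum_CE_C-|\rings|+\sum_SE_S$ edges. Substituting \eqref{eq:sheet} and $\sum k_S=2n_B$ yields
\[ \eta=E_0-\tfrac12n_T-n_Z+\sum_C(\chi_C-2)+2y-1 .\]
Now apply Lemma~\ref{lem:degree}, \eqref{eq:block} and $\chi_C\le V_C$.
\end{proof}

It remains to control the number of blocks. Let $\nu$ be the number of exact blocks, and let $\nu'$ be the number of those that have a free vertex.

\begin{lemma}\label{lem:rank}
The following inequalities hold.
\begin{enumerate}
\item[(a)] $y\le h+1$.
\item[(b)] $|\rings|\ge|\sheets|+\sum_CV_C-\nu-h-1$.
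\item[(c)] $r\ge\nu'+y-h-1$.
\item[(d)] $\frac12(n_B+n_T)\ge|\rings|-|\sheets|-\nu-h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangulation has one vertex, so its twisted 1--cocycles form a space of dimension $h+1$. Assign a complex number $a_v$ to each vertex of each flattened block, and $a_S$ to each sheet. Give an edge $e$ from $v$ to $v'$ in a block the value $\zeta(e)a_{v'}-a_v$. Give an edge on $S$ the value $(\zeta(e)-1)a_S$, and give zero edges the value $0$. This is a twisted cocycle on each tetrahedron. It is well defined on $N$ provided that one linear equation holds for each ring, namely that the two values agree there.

For (a), take the numbers constant on each component of $\mathcal G$. All equations hold, and the cocycle determines the $y$ constants.

For (b), allow all assignments. The cocycle vanishes only if every $a_S$ is zero and $\zeta(e)a_{v'}=a_v$ throughout the blocks. These assignments form a space of dimension $\nu$.

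For (c), choose a free vertex in each of the $\nu'$ blocks. Take the numbers constant on each of the $y_\iota$ components of $\mathcal G_\iota$, except that they are arbitrary at the chosen vertices. The equations of the rings labelled $\iota$ then hold automatically. The cocycle determines the assignment, because a face of an exact block has three distinct vertices, and so has a side avoiding the chosen one. There are $r+y_\iota-y$ other rings. Hence $(y_\iota+\nu')-(r+y_\iota-y)\le h+1$.

For (d), consider the span of the zero edges modulo boundaries of null faces. Let $R$ be the subspace spanned by the edges with a wedge of type $B$. We first show that
\begin{equation}\label{eq:R}
2\dim R\le n_B+n_T .
\end{equation}
Go around a zero edge and record the labels of the surrounding vertices relative to it. They change between two non-zero values at wedges of type $B$, change between zero and non-zero at wedges of type $T$, and are otherwise constant. So the number of wedges of type $T$ is even. It is positive if there is exactly one wedge of type $B$.

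Pair up the wedges of type $T$ at each zero edge. This glues copies of the null faces of the $n_T$ tetrahedra into a closed surface with $3n_T/2$ edges and at most $n_T/2$ components. Its triangles impose at least $n_T/2$ independent relations. So the edges with a wedge of type $T$ span a space of dimension at most $n_T$. If $j_1$ zero edges have one wedge of type $B$ and $j_2$ have more, it follows that $2\dim R\le2j_2+j_1+n_T$. This proves \eqref{eq:R}.

Each $\partial z_o$ gives an element of $R$. Hence the vectors $(a_o)\in\C^{\rings}$ for which
\[ \sum a_oz_o+(\text{a chain of null faces})=\partial\xi\]
holds for some twisted 3--chain $\xi$ form a subspace of codimension at most $\dim R+h$. No regular face occurs on the left. So $\xi$ vanishes on each non-exact block, and is determined by one coefficient on each exact block. Suppose these $\nu$ coefficients vanish. On each sheet, give the normal discs the coefficients of their tetrahedra in $\xi$, and give the polygons the coefficients $a_o$. Across each thin face, either coefficient determines the other. So one further condition for each sheet forces all $a_o$ to vanish. Thus $|\rings|\le\dim R+h+\nu+|\sheets|$, and (d) follows from \eqref{eq:R}.
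\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Any one-vertex triangulation with $n$ tetrahedra has $U\le3n/2$, as $F_\Delta\le1/2$ and $k(t)\le n$. If $c(N)\le2$, this gives $\av U\le9c(N)\le c(N)+16$.

Let $c(N)\ge3$. Parts (b) and (d) of Lemma~\ref{lem:rank} give $\frac12(n_B+n_T)\ge\sum V_C-2\nu-2h-1$. Insert this and part (c) into Lemma~\ref{lem:assemble}:
\[ \av U\le c(N)+4h+1+3y+\Big(2\nu-\nu'+\sum_C\big(\tfrac12(1-V_C)-\epsilon_C\big)\Big).\]
No block contributes positively to the last bracket. A non-exact block contributes $(1-V_C)/2$. An exact block with a free vertex contributes $(3-V_C)/2$. An exact block without one has $V_C\ge4$ and contributes $(5-V_C)/2-\epsilon_C$. Finally $y\le h+1$, so $\av U\le c(N)+7h+4$.
\end{proof}

\section{Complexity bounds on Dehn fillings}

\begin{theorem}\label{thm:main}
Let $M$ be a compact, orientable, irreducible 3--manifold bounded by an incompressible torus, and let $\tri$ be a triangulation of $M$ with two boundary triangles. For every $\alpha\in\Q\setminus\{0\}$ such that $M(\alpha)$ is irreducible,
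\[ s(\alpha)-\tw(\alpha)-7|\tri|-6\kappa(M)-9\;\le\; c(M(\alpha))\;\le\; s(\alpha)+|\tri|+d_0 .\]
\end{theorem}

\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. Let $G$ be the cyclic group from Lemma~\ref{lem:pivots}. If $G$ is trivial, then $s(\alpha)=\tw(\alpha)$ and the lower bound is negative. Otherwise, average Proposition~\ref{prop:lower} over the characters of $G$. By Lemma~\ref{lem:average}(a), every one-vertex triangulation of $M(\alpha)$ has $\av U\ge s(\alpha)-\tw(\alpha)-6\kappa(M)$. Theorem~\ref{thm:average} now gives
\begin{equation}\label{eq:final}
c(M(\alpha))\ge s(\alpha)-\tw(\alpha)-6\kappa(M)-7h-16,
\end{equation}
with $4$ in place of $16$ if $c(M(\alpha))\ge3$.

The dual graph of $\tri$ has $|\tri|$ nodes and $2|\tri|-1$ arcs. So $\pi_1(M(\alpha))$ is generated by $|\tri|$ elements. Since $\zeta$ is non-trivial, it follows that $h\le|\tri|-1$.
\end{proof}

\begin{theorem}\label{thm:knots}
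Let $M$ be the exterior of a non-trivial knot of crossing number $n$ in $\mathbb S^3$, with the standard framing. For every $\alpha\in\Q\setminus\{0\}$ such that $M(\alpha)$ is irreducible,
\[ s(\alpha)-\lfloor 1/|\alpha|\rfloor-13n-3\;\le\; c(M(\alpha))\;\le\; s(\alpha)+1408(n-1).\]
\end{theorem}

\begin{proof}
The proof of \cite[Theorem 8]{JRST} constructs a triangulation of $M$ with at most $1408(n-1)$ tetrahedra and boundary slopes $0,-1,\infty$. Apply Lemma~\ref{lem:upper} to it, with the sign of $\mu$ reversed.

Let $K$ be the knot and $g$ its genus, so that $2g\le n-1$. As before, we may assume that $G$ is non-trivial. The group $H^1(M(\alpha);\C_\zeta)$ embeds in $H^1(M;\C_\zeta)$. The Alexander module has $2g$ generators, so $h\le2g$.

The torsion spin$^c$ structure on the zero surgery has $\delta=d(\mathbb S^3_{-1}(K))$ by \cite[Section 3.3]{BG}. This number lies between $0$ and $2g$: it equals $2V_0$ of the mirror of $K$, where $V_{j+1}\le V_j\le V_{j+1}+1$ and $V_g=0$; see \cite{NW2}. The same holds for the mirror image, so $\kappa(M)\le2g$. In \eqref{eq:final} we thus have $6\kappa(M)+7h+16\le26g+16\le13n+3$.
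\end{proof}

\section{Examples}

\subsection{The figure eight knot}

Let $M$ be the exterior of the figure eight knot. Its Alexander polynomial $t^2-3t+1$ has no root on the unit circle, so $h=0$. Its $\pm1$--surgeries are the Brieskorn sphere $\Sigma(2,3,7)$ with its two orientations. This sphere has $d=0$, so $\kappa(M)=0$. All non-trivial fillings are irreducible with infinite fundamental group, and so have complexity at least three.

The knot is amphichiral, and $M$ has a ten-tetrahedron triangulation with boundary slopes $0,1,\infty$ \cite[Section 5.1]{JRST}. From \eqref{eq:final} and the proof of Lemma~\ref{lem:upper} we get
\[ s(\alpha)-4\;\le\;c(M(\alpha))\;\le\;s(\alpha)+8\qquad\text{for every rational $\alpha$ with }|\alpha|>1 .\]
For instance, let $f_1=f_2=1,\ f_3=2,\dots$ be the Fibonacci numbers. For $k\ge2$, the filling along $f_{k+1}/f_k$ has complexity between $k-4$ and $k+8$.

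\subsection{Knots in \texorpdfstring{$\mathbb S^1\times\mathbb S^2$}{S1 x S2}}

Let $K\subset\mathbb S^1\times\mathbb S^2$ have algebraic winding number $m\ge2$, and suppose its exterior $M$ is irreducible with incompressible boundary. The rational longitude of $M$ is the meridian of $K$, which has order $m$ in $H_1(M)$. So $\tw$ vanishes identically, and Theorem~\ref{thm:main} determines the complexity of every surgery on $K$ up to a single constant depending on $K$.

\end{document}
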